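# Quasi-isometric rigidity of big mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a closed oriented surface of genus at least two with a Cantor set removed. We prove that every quasi-isometry of its mapping class group is at finite distance from a map induced by a homeomorphism of $\Sigma$. The same holds for a large class of self-similar end spaces. Within this class the quasi-isometry type of the group determines the surface, so big mapping class groups realize continuum many quasi-isometry types. The proof takes place in a graph of curves of infinite rank, and recognizes Dehn twists as lines that separate its asymptotic cones.

## 1. Introduction

Fossas and Parlier [FP] sought graphs of curves that would do for infinite-type surfaces what the curve and pants graphs do in finite type. They constructed connected graphs of infinite rank and raised the question of distinguishing them up to quasi-isometry.

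This kind of question now has a canonical form. A subset of a topological group is *coarsely bounded* (CB) if it is bounded in every continuous left-invariant pseudometric. A Polish group generated by a CB set has a well-defined quasi-isometry type, that of the word metric of any open CB generating set [Ro]. Mann and Rafi [MR] showed that this applies to the mapping class groups $\mathrm{Map}(\Sigma)$ of many infinite-type surfaces. Kopreski and Shaji [KS] modelled these groups by graphs of arcs and curves. The basic problem is whether this geometry remembers the surface.

**Previous results.** In finite type, Behrstock–Kleiner–Minsky–Mosher [BKMM] and Hamenstädt [Ha] proved quasi-isometric rigidity. Their proofs rely on the rank being finite.

In infinite type the following were known.

- Mann and Rafi [MR] determined, under a tameness hypothesis, which groups are bounded.
- The group of the plane minus a Cantor set is hyperbolic (Bavard [Ba], Schaffer-Cohen [SC]).
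- Asymptotic dimension, rank and divergence were studied in [GRV, KS, BQR].
- For stable surfaces, a CB-generated group is hyperbolic or has infinite rank (Bar-Natan–Verberne [BV]).

Domat, Hoganson and Lyman [DHL], discussing Problem 2.46(b) of the new Kirby list, describe a quasi-isometric classification as "nowhere near in sight". For the related homeomorphism groups of countable Stone spaces, they prove that all unbounded CB-generated examples are quasi-isometric. To my knowledge, no big mapping class group was known to be quasi-isometrically rigid, and it was not known that infinitely many quasi-isometry types occur.

**New results.** Call $\Sigma=S\setminus E$ *admissible* if $S$ is a closed oriented surface of genus $g\ge2$ and $E$ is a nonempty compact totally disconnected subset satisfying:

$(*)$ $E\cong E\sqcup E$, and in every partition of $E$ into two clopen sets, at least one is homeomorphic to $E$.

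The basic example is a Cantor set. For admissible $\Sigma$, the group $\mathrm{Map}(\Sigma)$ is CB-generated (Proposition 2.3). Write $\mathrm{Map}^\pm(\Sigma)$ for the extended mapping class group.

**Theorem A.** *Let $\Sigma,\Sigma'$ be admissible. Every quasi-isometry $\mathrm{Map}(\Sigma)\to\mathrm{Map}(\Sigma')$ is at finite distance from $f\mapsto\psi f\psi^{-1}$ for a homeomorphism $\psi:\Sigma\to\Sigma'$, which is unique up to isotopy.*

**Corollary B.** *Let $\Sigma,\Sigma'$ be admissible.*

1. *$\mathrm{Map}(\Sigma)$ and $\mathrm{Map}(\Sigma')$ are quasi-isometric if and only if $\Sigma\cong\Sigma'$. The quasi-isometry group of $\mathrm{Map}(\Sigma)$ is $\mathrm{Map}^\pm(\Sigma)$.*
2. *In each genus $g\geq2$, continuum many quasi-isometry types occur.*
3. *Every CB-generated Polish group quasi-isometric to $\mathrm{Map}(\Sigma)$ has a continuous homomorphism to $\mathrm{Map}^\pm(\Sigma)$ that is a quasi-isometry.*

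We do not treat genus $0$, $1$ or $\infty$, nor the particular graphs $\mathcal G_K(M)$ of [FP].

**Method and credits.** We show that lines of Dehn twists about nonseparating curves separate asymptotic cones, and that they can be recognized by the way they do so. Separating cones by product regions is an idea of Behrstock and Minsky [BM]. The constants of the Masur–Minsky distance formula depend on the complexity, so we replace it by elementary estimates obtained by collapsing arcs. These are inspired by unicorn paths [HPW] and efficient geodesics [BMM]. The passage from cones to uniform bounds follows the scheme of [KL].

## 2. A graph of curves modelling the group

Fix an admissible $\Sigma$ and put $G=\mathrm{Map}(\Sigma)$. "Bounded" means bounded in terms of the surfaces and of the bounds in the hypotheses, independently of the particular curves involved. The letter $C$ denotes such a constant and may change from line to line.

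### Ends

**Lemma 2.1.** *There is a Cantor set $M\subset E$ such that a clopen subset of $E$ is homeomorphic to $E$ if and only if it meets $M$.*

*Proof.* Let $E=A\sqcup B$ be a clopen partition. Then $E\cong(A\sqcup E)\sqcup B$, so $A\sqcup E\cong E$ or $B\cong E$. In the second case also $A\sqcup E\cong A\sqcup B=E$. Thus any clopen set containing a clopen copy of $E$ is a copy of $E$.

Let $M$ be the closed set of points all of whose clopen neighbourhoods are copies of $E$. A clopen set missing $M$ is a finite disjoint union of clopen non-copies, so by $(*)$ it is not a copy. Hence $M\neq\emptyset$. It has no isolated points because $E\cong E\sqcup E$. ∎

Homeomorphisms preserve $M$. A *disk* is a closed disk in $S$ whose boundary misses $E$. By the classification of surfaces [Ri], any two disks meeting $M$ are homeomorphic by a map that matches their points of $E$ and extends a prescribed boundary homeomorphism.

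A disk is *small* if it does not contain all of $M$. A simple closed curve in $\Sigma$ is *large* if it bounds no small disk. Thus a large curve is either essential in $S$ or bounds a disk containing $M$. Fix a complete hyperbolic metric on $\Sigma$, and represent essential curves by geodesics unless stated otherwise.

### Filling graphs and markings

A *graph in $\Sigma$* is a finite embedded graph, possibly with loops and multiple edges. Its *faces* are the components of its complement in $S$. It *fills* if it is connected and each face is an open disk not containing $M$.

Any two filling graphs meet, and a connected graph containing a filling graph fills. Collapsing the components of a forest $B\subset\Gamma$ gives a graph $\Gamma/B$ in $\Sigma$, defined up to isotopy. It fills exactly when $\Gamma$ does.

A *marking* is a chain $x=(c_1,\dots,c_{2g+1})$ of curves whose union fills. Here "chain" means that consecutive curves meet once and the others are disjoint. We also write $x$ for the union. It has $2g$ vertices and two faces, both meeting $M$. The group $G$ acts transitively on markings, and every large curve crosses every marking. Intersection numbers of markings are summed over their curves.

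A curve is *$L$-short* in $\Gamma$ if it is homotopic in $\Sigma$ to a closed path of at most $L$ edges. A marking is $L$-short if its curves are. "Short" means $L$-short with $L$ bounded. We use three elementary facts throughout.

**(G1)** *Two curves that are $L$-short in the same graph intersect at most $L^2$ times. A boundary curve of a regular neighbourhood of a subgraph meets an $L$-short curve at most $2L$ times.*

Indeed, two edge paths can be perturbed to cross only near vertices, and such a boundary curve meets each edge at most twice.

**(G2)** *If $\Gamma$ fills and has at most $N$ vertices, it has a filling subgraph with at most $N+2g$ edges that contains every vertex. Some marking is $L(N,g)$-short in this subgraph.*

To see this, add to a spanning tree $2g$ edges giving a basis of $H_1(S;\mathbb Z/2)$. There is now one face. The remaining edges are disjoint arcs in that face, and one of them separates two points of $M$. Add it. A regular neighbourhood of the result is also a regular neighbourhood of a marking, and only finitely many ribbon graphs occur. We write $[\Gamma]$ for a marking obtained in this way.

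**(G3)** *Suppose $\Gamma$ and $\Delta$ have boundedly many vertices, and $\Gamma$ is contained in $\Delta$ or is obtained from $\Delta$ by collapsing a forest. Then curves short in $\Gamma$ are short in $\Delta$. If both fill, $i([\Gamma],[\Delta])$ is therefore bounded.*

A subset of $\Sigma$ is a *bounded graph* if it has a graph structure with boundedly many edges.

Let $X=X(\Sigma)$ have the markings as vertices, with an edge between $x$ and $y$ when $i(x,y)\le N_0$. The constant $N_0=N_0(g)$ is fixed by the next lemma. Write $d$ for the distance in $X$, and $x\approx y$ when $d(x,y)$ is bounded.

**Lemma 2.2.** *For suitable $N_0$, the graph $X$ is connected and $d(x,y)\le i(x,y)+C$.*

*Proof.* The graph $\Gamma=x\cup y$ has at most $i(x,y)+4g$ vertices. Extend spanning trees of its subgraphs $x$ and $y$ to spanning trees $Y$ and $Y'$ of $\Gamma$. Then $x$ is $(2g+1)$-short in $\Gamma/Y$, and $y$ is $(2g+1)$-short in $\Gamma/Y'$.

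Pass from $Y$ to $Y'$ by at most $i(x,y)+4g$ exchanges of a single edge. Consecutive one-vertex quotients are collapses of a common two-vertex graph. By (G3), their markings have intersection number bounded in terms of $g$. ∎

**Proposition 2.3.** *The group $G$ is CB-generated, and the orbit map $f\mapsto fx_0$ is a quasi-isometry $G\to X$.*

*Proof.* The open set $\{f:d(x_0,fx_0)\le1\}$ generates $G$, and the word length of $f$ differs from $d(x_0,fx_0)$ by at most one. We must show that this set is bounded in any continuous left-invariant pseudometric $d'$.

Let $G_D$ be the subgroup supported in a disk $D$. By continuity, $G_D$ is $d'$-bounded for some small disk $D$ meeting $M$. Such disks form one $G$-orbit, so the same holds for each of them. The stabilizer $G_0$ of $x_0$ contains $G_{D_1}G_{D_2}$ with finite index, where $D_1,D_2$ are disks in the two faces that together contain $E$. So $G_0$ is $d'$-bounded. Hausdorff distance between cosets now defines a $G$-invariant pseudometric $d''$ on $X=G/G_0$. It suffices to bound $d''(x,y)$ for adjacent $x,y$.

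Draw $x$ and $y$ transversally, with boundedly many crossings. Suppose some face of $x\cup y$ misses $M$. Choose an edge between a face $U$ meeting $M$ and a face missing $M$, and say the edge lies in $x$. Push a subarc of it into $U$, across some but not all of $M\cap U$.

This gives a marking $x'$ that has the same crossing pattern with $y$, and one more face now meets $M$. The graph $x\cup x'$ consists of $x$ and one extra arc, and all three of its faces meet $M$. So $(x,x')$ lies in one of finitely many $G$-orbits, and $d''(x,x')$ is bounded.

After boundedly many such moves every face meets $M$. The resulting pair again lies in one of finitely many orbits. ∎

### Projections

We use the subsurface distances of Masur and Minsky [MM2]. Let $F$ be an annulus about a large curve, or a finite-type subsurface, other than a pair of pants, with a large boundary curve. Every marking cuts $F$. Since $d_F$ is bounded in terms of intersection number,
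$$d_F(x,y)\le C\,d(x,y)+C.$$
For the annulus about $\gamma$ we write $d_\gamma$. The quantity $d_\gamma(x,T_\gamma^kx)$ differs from $|k|$ by a bounded amount. If $\delta\ne\gamma$ is disjoint from $\gamma$, then $d_\gamma(x,T_\delta^kx)$ is bounded.

There are arbitrarily many disjoint large curves, so twisting about them shows that $X$ has infinite rank.

## 3. Collapsing arcs

An *arc system* $B$ is a union of finitely many disjoint embedded compact geodesic arcs, possibly points. Its *size* is the number of arcs. Their lengths play no role.

Given a marking $x$, add to it the arcs of $B$ that meet it, and collapse each of these arcs. Call the resulting filling graph $x/B$. If $B$ has size $N$, then $x/B$ has at most $2g+N$ vertices, however often $x$ crosses $B$. Put
$$R_B(x)=[x/B].$$
By (G2), $R_B(x)$ is short in a bounded filling graph consisting of the arcs of $B$ that meet $x$ and boundedly many edges of $x\cup B$.

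**Lemma 3.1.** *Let $B$ have bounded size. Then $d(R_Bx,R_By)\le C\,d(x,y)$. If $B\subset y$, then $d(R_Bx,y)\le C\,d(x,y)+C$.*

*Proof.* If $i(x,y)$ is bounded, then $(x\cup y)/B$ has boundedly many vertices and contains both $x/B$ and $y/B$. By (G3), $i(R_Bx,R_By)$ is bounded. Apply this along a geodesic of $X$. If $B\subset y$, then $R_By\approx y$ by (G3). ∎

Let $\gamma$ be large, and fix a point of $\gamma$ lying on no other closed geodesic. Given $x$, let $b$ be $\gamma$ minus an interval about this point, so small that $b$ contains all crossings of $x$ with $\gamma$. Put $R_\gamma(x)=[(x\cup\gamma)/b]$.

The curve $\gamma$ is a single edge of this quotient. Hence, for some $N_1=N_1(g)\ge2$, the map $R_\gamma$ takes values in
$$P(\gamma)=\{x\in X:i(x,\gamma)\le N_1\}.$$

**Lemma 3.2.**

(a) *If $i(x,y)$ is bounded, so is $i(R_\gamma x,R_\gamma y)$. Thus $R_\gamma$ is uniformly Lipschitz.*

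(b) *If $i(x,\gamma)$ is bounded, so is $i(x,R_\gamma x)$. Thus $d(y,R_\gamma y)\le C\,d(y,P(\gamma))+C$ for all $y$.*

(c) *If a curve $\alpha$ has bounded intersection with $x$ and with $\gamma$, it has bounded intersection with $R_\gamma x$.*

*Proof.* Apply (G1) and (G3) to $(x\cup y\cup\gamma)/b$, to $x\cup\gamma$, and to $(x\cup\alpha\cup\gamma)/b$, respectively. ∎

A *twist line of $\gamma$* is a set $\{T_\gamma^kx:k\in\mathbb Z\}$ with $x\in P(\gamma)$. It is *nonseparating* if $\gamma$ is.

**Lemma 3.3.** *Let $\gamma$ be large and $x\in P(\gamma)$.*

(a) *The map $k\mapsto T_\gamma^kx$ extends to a quasi-isometric embedding of $\mathbb Z^3$, with uniform constants.*

(b) *If a large curve $\eta$ crosses $\gamma$, then $d_\eta$ is bounded on $P(\gamma)$. For every large $\eta\ne\gamma$, it is bounded on each twist line of $\gamma$.*

(c) *If $\gamma$ is nonseparating, then $x\approx x'$ for some marking $x'$ with first curve $\gamma$.*

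(d) *If $\gamma,\gamma'$ are nonseparating and $P(\gamma)$ lies in a finite neighbourhood of $P(\gamma')$, then $\gamma=\gamma'$.*

*Proof.* Up to homeomorphism of $S$, there are finitely many possibilities for $x\cup\gamma$ together with the list of its faces that meet $M$. A regular neighbourhood of $x\cup\gamma$ has genus $g\ge2$. It therefore contains curves $\alpha,\beta$, essential in $S$, with $\gamma,\alpha,\beta$ disjoint and distinct. If $\gamma$ is nonseparating, it also contains a marking starting with $\gamma$. By finiteness, all these can be chosen to have bounded intersection with $x$.

This gives (c). For (a), twist about $\gamma,\alpha,\beta$ and use the three annular distances for the lower bound. Part (b) follows from the properties of $d_\eta$ recalled above.

For (d), suppose $\gamma\ne\gamma'$. There is a nonseparating $\eta$ crossing $\gamma'$ with $i(\eta,\gamma)=0$: take $\eta=\gamma$ if these cross, and otherwise twist $\gamma'$ about a curve of $\Sigma\setminus\gamma$ that crosses it. Then $T_\eta$ preserves $P(\gamma)$, so $d_\eta$ is unbounded on $P(\gamma)$. By (b) it is bounded on $P(\gamma')$, a contradiction. ∎

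### Chains of product regions

Define a pseudometric $\rho$ on $X$ by
$$\rho(x,y)=\min\sum_{j=1}^{k-1}\bigl(1+i(\gamma_j,\gamma_{j+1})\bigr).$$
The minimum is over sequences $\gamma_1,\dots,\gamma_k$ of large curves from the first curve of $x$ to the first curve of $y$. It plays the role of distance in a curve graph. Note that $\rho\le(N_0+1)d$.

**Lemma 3.4.** *Suppose $\rho(x,y)$ is bounded. Then there are markings $x=x_0,\dots,x_m=y$ and large curves $\eta_1,\dots,\eta_m$ such that $m$, $i(x_{j-1},\eta_j)$ and $i(x_j,\eta_j)$ are bounded, and*
$$d(x_j,y)\le C\,d(x,y)+C.$$

*Proof.* There is a sequence $x,\gamma_1,\dots,\gamma_k,y$ of bounded length, with each $\gamma_j$ large and consecutive intersection numbers bounded.

By Lemma 3.2(c), some marking has bounded intersection with both $\gamma_j$ and $\gamma_{j+1}$. Inserting one of its curves, we may assume that *of any two consecutive curves, at least one is essential in $S$*. We induct on $k$ for sequences with this property, allowing the bounds to grow at each step. The case $k=1$ is immediate.

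Put $\eta_1=\gamma_1$ and $x_1=R_{\gamma_1}(y)$. By Lemma 3.2, $d(x,x_1)\le C\,d(x,y)+C$. The marking $x_1$ is short in a graph $\Gamma$ consisting of $\gamma_1$ and boundedly many other edges of $\gamma_1\cup y$. Shorten those edges slightly at both ends, retaining all their interior crossings with $\gamma_2,\dots,\gamma_k$. This gives an arc system $B\subset y$ of bounded size.

For $j\ge2$, let $Z_j$ be the union of $\gamma_j$ with the arcs of $B$ that meet it. Define a large curve $\gamma_j'$ as follows.

- If $Z_j$ contains a loop essential in $S$, let $\gamma_j'$ be an embedded cycle of $Z_j/B$ that is essential in $S$. It is short, because $Z_j/B$ has boundedly many vertices.
- Otherwise, some boundary curve $\gamma_j'$ of a regular neighbourhood of $Z_j$ bounds a disk containing $Z_j$. This disk contains the disk bounded by $\gamma_j$, so it contains $M$.

The first case occurs for at least one of any two consecutive indices. The graphs
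$$(\Gamma\cup\gamma_2)/B,\qquad(\gamma_j\cup\gamma_{j+1}\cup B)/B,\qquad(\gamma_k\cup y)/B$$
have boundedly many vertices. By (G1) and (G3), consecutive terms of $x_1,\gamma_2',\dots,\gamma_k',y$ have bounded intersection. Apply the induction hypothesis to this shorter sequence. ∎

### Intervals

**Lemma 3.5.** *Let $A,B$ be disjoint arc systems of bounded size, let $w\in X$, and put $z=R_{A\cup B}(w)$. Then $d(z,R_Aw)$ or $\rho(z,R_Bw)$ is bounded.*

*Proof.* Discard the arcs that miss $w$. In the graph $\Delta=w\cup A\cup B$, let $Z$ be the union of $B$ and all edges with both endpoints in $B$. Then $Z$ misses $A$ and has boundedly many components. Moreover $Z/B$ is a subgraph of both $w/B$ and $w/(A\cup B)$. Take a thin regular neighbourhood of $Z$.

If one of its boundary curves is large, that curve has bounded intersection with $z$ and with $R_Bw$ by (G1). If a component of $Z$ fills, then $z\approx R_Bw$ by (G3). In both cases $\rho(z,R_Bw)$ is bounded.

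Otherwise, each component of $Z$ lies in a small disk bounded by a boundary curve of its neighbourhood. These disks are nested or disjoint. Let $D$ be the union of the maximal ones.

Choose a bounded filling graph $\Gamma\subset\Delta$ containing $A\cup B$ in which $z$ is short. Choose a bounded filling graph $\Gamma'\subset w\cup A$ in which $R_Aw$ is short. We may take both inside $A\cup B\cup Y$, where $Y$ is a union of boundedly many edges of the graph $w\cup A$.

Each edge in $Y$ is subdivided in $\Delta$ only at points of $B$. All its pieces except the first and last therefore lie in $Z$, so it meets $\partial D$ at most twice. Hence $\Gamma\cup\partial D$ and $A\cup Y\cup\partial D$ are bounded graphs.

Put $\Theta=(\Gamma\setminus\operatorname{int}D)\cup\partial D$. Every component of $\partial D$ meets $\Gamma$, so $\Theta$ is connected. Its faces are interiors of small disks or faces of $\Gamma\cup\partial D$, so it fills. Since $B\subset\operatorname{int}D$, we have $\Theta\cup\Gamma'\subset A\cup Y\cup\partial D$. Thus both $\Theta\cup\Gamma$ and $\Theta\cup\Gamma'$ are bounded graphs, and (G3) gives $z\approx[\Theta]\approx R_Aw$. ∎

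Let $I_N(x,y)$ be the set of markings that are $N$-short in some filling graph with at most $N$ edges, each a geodesic arc contained in $x$ or in $y$. This set is symmetric in $x,y$ and increases with $N$. If $B\subset y$ has bounded size, then $R_B(x)\in I_N(x,y)$ for a bounded $N$.

**Lemma 3.6.** *There is $N_2$ such that the following hold. In (a)–(c), $z\in I_N(x,y)$, and $C,N'$ depend on $N$.*

(a) *$d(z,x)$ and $d(z,y)$ are at most $C\,d(x,y)+C$.*

(b) *For every $w\in X$, either $d(z,I_{N'}(x,w))\le C$ or $\rho(z,I_{N'}(w,y))\le C$.*

(c) *$\rho(z,I_{N_2}(x,y))\le C$.*

(d) *$I_{N_2}(x,y)$ contains a sequence from $x$ to $y$ whose steps have $\rho$-length at most $N_2$.*

*Proof.* Let $z$ be short in $\Gamma$, as in the definition. Shorten the edges of $\Gamma$ slightly at both ends, retaining all their interior crossings with $x$ and $w$. Let $A$ consist of the shortened edges lying in $x$, and let $B\subset y$ consist of the others.

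The graph $(x\cup\Gamma)/B$ has boundedly many vertices, so $z\approx R_Bx$. Lemma 3.1 gives (a). By repeated use of Lemma 3.5, $R_Bx$ is at bounded $\rho$-distance from $R_bx$ for a single arc $b$ of $B$, or from $x$ if $B$ is empty. This gives (c).

The graph $(w\cup\Gamma)/(A\cup B)$ also has boundedly many vertices, so $z\approx R_{A\cup B}w$. Lemma 3.5 gives (b).

For (d), let $\beta$ be the first curve of $y$. Start from a point where $\beta$ crosses $x$, and grow an arc $b\subset\beta$ by one crossing at a time. For consecutive arcs $b\subset b'$, the graph $(x\cup b')/b$ has boundedly many vertices, so $R_bx\approx R_{b'}x$. At the start, $R_bx\approx x$. At the end, $\beta$ is short in $(x\cup\beta)/b$, so $\rho(R_bx,y)$ is bounded. ∎

**Lemma 3.7.** *There are $N_3,C_0$ such that, if the sets $I_{N_3}(x,x')$ and $I_{N_3}(y,y')$ are at $\rho$-distance at least $C_0$, then*
$$d(x,x')\le C_0\bigl(d(x,y)+d(x',y')+1\bigr).$$

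*Proof.* With the notation of Lemma 3.6(b), take $N_2\le N_2'\le N_2''$ and put $N_3=N_2''$. By (d), some $z\in I_{N_2}(x,y)$ has $\rho$-distance at least $C_0/2-N_2$ from both sets.

For $C_0$ large, (b) with $w=y'$ gives $z'\in I_{N_2'}(x,y')$ with $z'\approx z$, because the second alternative is excluded. Applying (b) to $z'\in I_{N_2'}(y',x)$ with $w=x'$ likewise gives $z''\in I_{N_3}(y',x')$ with $z''\approx z'$. Now bound $d(x,z)$ and $d(z'',x')$ by (a). ∎

## 4. Separating lines in asymptotic cones

Fix a nonprincipal ultrafilter $\omega$. Let $X_\omega$ be an asymptotic cone of $X$, with scales $r_n\to\infty$. Statements about sequences are understood to hold for $\omega$-almost all $n$.

For a sequence $\gamma=(\gamma_n)$ of large curves, let $P_\omega(\gamma)$ be the ultralimit of the sets $P(\gamma_n)$. By Lemma 3.2, it contains every point $(x_n)$ with $i(x_n,\gamma_n)$ bounded. When nonempty it is a Lipschitz retract of $X_\omega$, hence path connected.

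In that case the maps $T_{\gamma_n}^{\lfloor sr_n\rfloor}$ define an isometric flow preserving $P_\omega(\gamma)$. Its orbits in $P_\omega(\gamma)$ are the *twist lines* of $\gamma$. By Lemma 3.3(a), each is a bi-Lipschitz line contained in a bi-Lipschitz copy of $\mathbb R^3$.

**Definition.** A *sheet* in $X_\omega$ is a bi-Lipschitz embedding $e:\mathbb R^2\to X_\omega$, together with a Lipschitz function $h:X_\omega\to\mathbb R$, such that $h(e(s,t))=t$ and $h$ is locally constant off $e(\mathbb R^2)$. Its *level lines* are $\ell_t=e(\mathbb R\times\{t\})$.

Bi-Lipschitz homeomorphisms carry sheets to sheets. The set $\{h>t\}$ is open and closed in $X_\omega\setminus\ell_t$. Therefore:

**(S)** *A connected set on which $h$ takes values below and above $t$ meets $\ell_t$.*

**Proposition 4.1.** *Let $x_0$ be a marking with first curve $\gamma$. In any asymptotic cone based at $x_0$, the twist line of $\gamma$ through the base point is the level line $\ell_0$ of a sheet.*

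*Proof.* Choose disks $D_1,D_2$ in the two faces of $x_0$ that together contain $E$. Let $F$ be the complement in $S$ of these disks and an annulus about $\gamma$. It is connected, of genus $g-1$, with four boundary components. Let $\varphi$ be a pseudo-Anosov mapping class supported on $F$, with invariant geodesic laminations $\lambda^\pm$.

The curve graph of $F$ is hyperbolic and $\varphi$ acts loxodromically on it [MM1]. Let $h(x)$ be the least $m\in\mathbb Z$ minimizing $d_F(x,\varphi^mx_0)$. Then $h$ is coarsely Lipschitz, $h(\varphi x)=h(x)+1$, and $h(T_\gamma^k\varphi^mx_0)-m$ is bounded. Together with Lemma 3.3(a), this shows that $(k,m)\mapsto T_\gamma^k\varphi^mx_0$ is a quasi-isometric embedding of $\mathbb Z^2$. Call its image $Q$.

We will find $m_1$ such that
$$|h(x)-h(y)|\ge2m_1\quad\Longrightarrow\quad d(y,Q)\le C\,d(x,y)+C.\tag{1}$$
It follows that the rescaled limit of $h$ is locally constant off the limit of $Q$, which proves the proposition.

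The laminations $\lambda^\pm$ are minimal, filling and transverse. So there are leaf segments $a_0\subset\lambda^-$ and $b_0\subset\lambda^+$ whose union is connected and carries $\pi_1F$. Arrange that neither contains an endpoint of the other. For geodesic segments $a,b$ sufficiently close to $a_0,b_0$, the graph $a\cup b$ is isotopic to $a_0\cup b_0$.

*Claim.* If $h(y)$ is large enough, $y$ contains such a segment $b$. If $-h(x)$ is large enough, $x$ contains such a segment $a$.

Suppose $h(y_n)\to+\infty$. Choose an essential arc $\sigma_n$ of a curve of $y_n$ in $F$, and a nonperipheral curve $\alpha_n\subset F$ disjoint from it. Then $\alpha_n$ converges to $\lambda^+$ in the boundary of the curve graph. By Klarreich's theorem [Kl], every Hausdorff limit of the $\alpha_n$ contains $\lambda^+$.

The geodesic arcs $\sigma_n$ all meet a fixed compact subset of the interior of $F$. A subsequence therefore accumulates on a maximal geodesic $l$ of that interior, and $l$ does not cross $\lambda^+$. The complementary regions of $\lambda^+$ are ideal polygons and crowns. A geodesic inside a crown cannot reach or spiral to its closed boundary at both ends. Hence $l$ is a leaf of $\lambda^+$ or is asymptotic to one. Half-leaves are dense in $\lambda^+$, so $l$ contains segments arbitrarily close to $b_0$, and so do the $\sigma_n$ along the subsequence. This proves the claim for $y$. The argument for $x$ is symmetric.

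To prove (1), exchange $x,y$ if necessary and apply a power of $\varphi$, so that $h(x)\le-m_1$ and $h(y)\ge m_1$. For $m_1$ large, take $a\subset x$ and $b\subset y$ as in the claim, and put $z=R_b(x)$. By Lemma 3.1, $d(z,y)\le C\,d(x,y)+C$.

Fix a finite set $\Lambda$ of curves that includes $\partial F$ and fills $F$. Its curves are short in $a\cup b$, hence in $x/b$. So $i(z,\Lambda)$ is bounded. Thus $z\cap F$ consists of boundedly many arcs and curves, from a fixed finite set of isotopy classes with endpoints free on $\partial F$. Pushing the boundary twisting out of $F$, we can draw $z$ so that it meets $x_0$ boundedly many times in $F$.

The marking $x_0$ misses $D_1$ and $D_2$. In the annulus about $\gamma$, the marking $z$ has boundedly many arcs. Their twisting numbers differ by a bounded amount, because curves of $z$ meet at most once. So $i(z,T_\gamma^kx_0)$ is bounded for some $k$. Hence $d(z,Q)$ is bounded, which proves (1). ∎

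The converse is the main step.

**Proposition 4.2.** *For any sheet in any asymptotic cone of $X$, the level line $\ell_t$ is a nonseparating twist line for a dense set of $t$.*

*Proof.* **Step 1: $h$ is constant on every twist line.** A twist line lies in a bi-Lipschitz $\mathbb R^3$. The intersection of this $\mathbb R^3$ with any $\ell_t$ is closed and has dimension at most one, so it does not separate $\mathbb R^3$. By (S), $h$ is constant on the $\mathbb R^3$.

**Step 2: if $h$ takes values below and above $t$ on $P_\omega(\gamma)$, then $\ell_t$ is a twist line of $\gamma$.** Follow a path in $P_\omega(\gamma)$ from a point where $h<t$ to the first point $p$ where $h=t$. By Step 1, the twist flow preserves $h$ on $P_\omega(\gamma)$. So every point of the twist line through $p$ has $h=t$ and is a limit of points with $h<t$. This twist line therefore lies in $\ell_t$. Both are bi-Lipschitz lines, so they coincide.

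**Step 3: if the $\gamma_n$ are separating, then $h$ is constant on $P_\omega(\gamma)$.** Number the two sides of $\gamma_n$. For $x,y\in P(\gamma_n)$, form the graph consisting of $\gamma_n$, the part of $x$ on side 1, and the part of $y$ on side 2. It is a bounded filling graph. Let $x*y$ be its marking.

By (G3), $x*x\approx x$. Also, replacing either argument by a marking of $P(\gamma_n)$ that has bounded intersection with it moves $x*y$ a bounded distance. Applying $R_{\gamma_n}$ to geodesics of $X$, we see that $*$ is coarsely Lipschitz. It induces a Lipschitz operation on $P_\omega(\gamma)$ with $p*p=p$.

Suppose $p,q\in P_\omega(\gamma)$ and $h(p)\ne h(q)$. Exchanging both the points and the sides if necessary, assume $h(p)\ne h(q*p)$. Take $t$ strictly between these two values. By Step 2, $\ell_t$ is a twist line of $\gamma$.

Let $\sigma$ be a path from $p$ to $q$ in $P_\omega(\gamma)$. For every $p'\in P_\omega(\gamma)$ close enough to $p$, (S) shows that both paths $\sigma*p$ and $\sigma*p'$ meet $\ell_t$. We construct $p'$ for which this is impossible.

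Write $p=(p_n)$ with $p_n\in P(\gamma_n)$. In each face of $p_n\cup\gamma_n$ that meets $M$, enclose the ends in two disjoint disks, both meeting $M$. In each other face that meets $E$, enclose them in one disk. Remove these disks from side 2 to obtain $F_n$, regarding a disk with a single end as a puncture.

Either $F_n$ has positive genus, or side 2 contains $M$ and at least four disks were removed. So $F_n$ supports a pseudo-Anosov mapping class $\varphi_n$. Only finitely many configurations occur in $S$. We can therefore choose $\varphi_n$ and a nonperipheral curve $\alpha_n\subset F_n$ so that $i(p_n,\alpha_n)$ and $i(p_n,\varphi_np_n)$ are bounded and
$$d_{F_n}(\alpha_n,\varphi_n^k\alpha_n)\ge c|k|-C$$
for a uniform $c>0$.

Put $k_n=\lfloor\varepsilon r_n\rfloor$ and $p_n'=\varphi_n^{k_n}p_n$, so that $d(p,p')\le C\varepsilon$. For every $x\in P(\gamma_n)$, the marking $x*p_n$ has bounded intersection with $\alpha_n$, and $x*p_n'$ has bounded intersection with $\varphi_n^{k_n}\alpha_n$. So in the pseudometric $\lim_\omega d_{F_n}/r_n$, the paths $\sigma*p$ and $\sigma*p'$ are at distance at least $c\varepsilon$. This pseudometric vanishes on each twist line of $\gamma$. For small $\varepsilon>0$ we have a contradiction.

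**Step 4: conclusion.** Suppose there is an open interval $J$ such that no $\ell_t$ with $t\in J$ is a nonseparating twist line. By Steps 2 and 3, $h$ is constant on every $P_\omega(\gamma)$ on which it takes a value in $J$.

If $p,q\in X_\omega$ have representatives at bounded $\rho$-distance, Lemma 3.4 joins them by a finite chain of sets $P_\omega(\eta_j)$, with consecutive sets meeting. Hence:

$(\dagger)$ *If $\rho(p_n,q_n)$ is bounded and $h(p)\in J$, then $h(q)=h(p)$.*

Take $t\ne t'$ in $J$, and put
$$x=e(0,t),\quad x'=e(s_0,t),\quad y=e(0,t'),\quad y'=e(s_0,t').$$
For large $s_0$ we have $d(x,x')>C_0(d(x,y)+d(x',y'))$. By Lemma 3.7, there are $z_n\in I_{N_3}(x_n,x_n')$ and $w_n\in I_{N_3}(y_n,y_n')$ with $\rho(z_n,w_n)<C_0$.

Divide $[0,s_0]$ into $k$ equal parts, which subdivides $\ell_t$ between $x$ and $x'$. Apply Lemma 3.6(b) at most $k-1$ times, and then Lemma 3.6(c). We obtain consecutive subdivision points $u,v$ and markings $z_n'\in I_{N_2}(u_n,v_n)$ with $\rho(z_n,z_n')$ bounded independently of $n$.

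By Lemma 3.6(a), the point $z'=(z_n')$ lies within $Cs_0/k$ of $\ell_t$. Here $C$ does not depend on $k$, because $N_2$ does not. In the same way we find $w'$ within $Cs_0/k$ of $\ell_{t'}$, with $\rho(w_n,w_n')$ bounded.

For large $k$, the values $h(z')$ and $h(w')$ are distinct points of $J$, while $\rho(z_n',w_n')$ is bounded. This contradicts $(\dagger)$. ∎

## 5. From cones to curves

Let $\mathcal N(\Sigma)$ be the graph of nonseparating curves, with edges for disjointness. Put $X'=X(\Sigma')$.

**Proposition 5.1.** *For every $K$ there is $C$ with the following property. For each $(K,K)$-quasi-isometry $f:X\to X'$, there is an isomorphism $\Phi:\mathcal N(\Sigma)\to\mathcal N(\Sigma')$ such that $f(P(\gamma))$ lies in the $C$-neighbourhood of $P(\Phi\gamma)$ for all $\gamma\in\mathcal N(\Sigma)$.*

*Proof.* *Claim.* For each $\varepsilon>0$ there is $m_0$ such that, for every such $f$, every marking $x$ with first curve $\gamma$, and every $m\ge m_0$, the three points
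$$f(x),\quad f(T_\gamma^mx),\quad f(T_\gamma^{2m}x)$$
lie within $\varepsilon m$ of a single nonseparating twist line.

By transitivity we may take $x=x_0$. Suppose the claim fails for maps $f_n$ and integers $m_n\to\infty$. Take cones with scales $m_n$, based at $x_0$ and at $f_n(x_0)$. The limit of the $f_n$ is a bi-Lipschitz homeomorphism. It carries the sheet of Proposition 4.1 to a sheet whose line $\ell_0$ contains the three limit points. By Proposition 4.2, some nonseparating twist line passes within $\varepsilon/2$ of all three. This contradiction proves the claim.

Put $u=f(x)$ and $v=f(T_\gamma^mx)$. Their distance grows linearly in $m$. Suppose both lie within $\varepsilon m$ of a twist line of $\delta$. By Lemma 3.3(a),(b), for a uniform $c>0$,
$$d_\delta(u,v)\ge(3c-C\varepsilon)m-C,\qquad d_\eta(u,v)\le C\varepsilon m+C\quad\text{for large curves }\eta\ne\delta.$$
Fix $\varepsilon$ small and then $m_0$ large, so that for $m\ge m_0$ the claim holds and these estimates give
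$$d_\delta(u,v)\ge2cm,\qquad d_\eta(u,v)\le cm\quad(\eta\ne\delta).\tag{2}$$
Thus $\delta=\delta(x,m)$ is determined by $u$ and $v$, and the claim gives $\delta(x,m)=\delta(x,2m)$.

Let $x'$ be another marking with first curve $\gamma$. Since $d(T_\gamma^mx,T_\gamma^mx')=d(x,x')$, the estimates (2) give $\delta(x,m)=\delta(x',m)$ for large $m$. So $\Phi(\gamma)=\delta(x,2^jm_0)$ is independent of $x$ and of $j\ge0$.

Taking $j=0$ shows that $f(x)$ is within $\varepsilon m_0$ of $P(\Phi\gamma)$. By Lemma 3.3(c), $f(P(\gamma))$ lies in a uniform neighbourhood of $P(\Phi\gamma)$. Apply the same construction to a quasi-inverse of $f$. By Lemma 3.3(d), this produces the inverse of $\Phi$.

Finally, let $\alpha$ be a nonseparating curve disjoint from $\gamma$. The number $i(T_\gamma^mx,\alpha)$ does not depend on $m$, so the points $T_\gamma^mx$ stay in a finite neighbourhood of $P(\alpha)$. Their images stay in a finite neighbourhood of $P(\Phi\alpha)$, and by (2) they are unbounded for $d_{\Phi\gamma}$. By Lemma 3.3(b), $\Phi\gamma$ does not cross $\Phi\alpha$. The same applies to $\Phi^{-1}$. ∎

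## 6. From curves to homeomorphisms

We use three published results.

- **Irmak [Ir].** For a compact orientable surface $W$ of genus at least two with nonempty boundary, the natural map from its extended mapping class group to $\mathrm{Aut}\,\mathcal N(W)$ is an isomorphism. Isotopies may move the boundary.
- **Hernández–Morales–Valdez [HMV]; Bavard–Dowdall–Rafi [BDR].** Every isomorphism between the full curve graphs of orientable infinite-type surfaces is induced by a homeomorphism, unique up to isotopy.
- **Humphries generators with boundary; see [LP].** Let $W$ have genus $g\ge2$ and $m\ge1$ boundary components. Then $W$ is a regular neighbourhood of a system $\mathcal A$ consisting of a chain $c_1,\dots,c_{2g}$ and $m-1$ further disjoint curves, each meeting $c_2$ once and missing the other $c_j$. For a suitable boundary curve $c_0$ of a neighbourhood of $c_1\cup c_2\cup c_3$, the curves of $\mathcal A\cup\{c_0\}$ are nonseparating and pairwise meet at most once. Their twists generate the mapping class group of $W$ relative to its boundary.

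**Proposition 6.1.** *For admissible $\Sigma,\Sigma'$, every isomorphism $\Phi:\mathcal N(\Sigma)\to\mathcal N(\Sigma')$ is induced by a homeomorphism, unique up to isotopy.*

*Proof.* For a set $\mathcal B$ of nonseparating curves, let $\mathcal B^\perp$ be the set of nonseparating curves having zero intersection with all of them. Suppose $\mathcal B$ is finite, has at least two elements, and has connected union. Let $W(\mathcal B)$ be a regular neighbourhood of the union, together with the complementary disks that miss $E$. Let $\partial\mathcal B$ be its set of nonseparating boundary curves. Then
$$\partial\mathcal B=\mathcal B^\perp\cap\mathcal B^{\perp\perp}.$$
The inclusion $\subset$ is clear. Any other $\zeta\in\mathcal B^\perp$ is crossed by a curve $\beta$ outside $W(\mathcal B)$, hence by $T_\beta\zeta\in\mathcal B^\perp$. So $\Phi$ commutes with $\partial$.

**Step 1: $\Phi$ preserves intersection number one.** Let $\alpha,\beta$ cross. We claim that $W(\alpha,\beta)$ is a one-holed torus if and only if $\partial\{\alpha,\beta\}=\emptyset$ and no two distinct curves of $\{\alpha,\beta\}^{\perp\perp}$ are disjoint.

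The complement of a one-holed torus has positive genus and is filled by its nonseparating curves. So in that case $\{\alpha,\beta\}^{\perp\perp}$ is exactly the set of nonseparating curves in the torus, and both conditions hold.

Conversely, if all boundary curves of $W(\alpha,\beta)$ separate $S$, then $\alpha$ is nonseparating in $W(\alpha,\beta)$, which therefore has positive genus. Unless it is a one-holed torus, it contains two distinct disjoint nonseparating curves, and these lie in $\{\alpha,\beta\}^{\perp\perp}$. This proves the claim.

For a pair filling a one-holed torus we use Ivanov's criterion [Iv]: $i(\alpha,\beta)=1$ if and only if there are nonseparating $\alpha',\beta'$ with
$$i(\alpha',\alpha)=i(\beta',\beta)=i(\alpha',\beta')=0,\qquad i(\alpha',\beta)\ne0,\qquad i(\beta',\alpha)\ne0.$$
In one direction, extend to a chain $\beta',\alpha,\beta,\alpha'$. In the other, $\alpha'$ and $\beta'$ cross the torus in disjoint essential arcs with the slopes of $\alpha$ and $\beta$, which forces $i(\alpha,\beta)=1$.

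So $\Phi$ preserves intersection number one, and counting maximal chains gives $g=g'$. When $i(\alpha,\beta)=1$, the curves $T_\alpha^{\pm1}\beta$ are the two curves of the torus that meet both $\alpha$ and $\beta$ once. Hence $\Phi$ carries this pair to the pair $T_{\Phi\alpha}^{\pm1}\Phi\beta$.

**Step 2: $\Phi$ preserves full subsurfaces.** Call $W\subset\Sigma$ *full* if it is obtained from $S$ by removing the interiors of finitely many disjoint disks, each meeting $E$, that cover $E$.

Call a set of nonseparating curves *closed* if it has two properties: it contains $T_\alpha^{\pm1}\beta$ whenever it contains $\alpha,\beta$ with $i(\alpha,\beta)=1$; and it contains $\partial\mathcal B$ whenever it contains a three-chain $\mathcal B$. The map $\Phi$ preserves closed sets, and $\mathcal N(W)$ is closed.

Take $\mathcal A\subset\mathcal N(W)$ as above. Any closed set containing $\mathcal A$ contains $\mathcal A^+=\mathcal A\cup\{c_0\}$. If it contains $f\mathcal A^+$ for a mapping class $f$ of $W$, then it contains
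$$fT_\alpha^{\pm1}\mathcal A^+=T_{f\alpha}^{\pm1}f\mathcal A^+\qquad(\alpha\in\mathcal A^+).$$
The mapping class group of $W$ acts transitively on $\mathcal N(W)$. So $\mathcal N(W)$ is the smallest closed set containing $\mathcal A$.

Put $W'=W(\Phi\mathcal A)$. It has genus $g$, so it is full, and $\Phi\mathcal N(W)\subset\mathcal N(W')$. The systems $\mathcal A$ and $\Phi\mathcal A$ have the same number of crossings, so $\chi(W')\ge\chi(W)$.

The same argument for $\Phi^{-1}$ gives a full $W''$ with $\Phi^{-1}\mathcal N(W')\subset\mathcal N(W'')$ and $\chi(W'')\ge\chi(W')$. Since $\mathcal A\subset\mathcal N(W'')$, we can isotope $W$ into $W''$. Each complementary disk of $W$ then contains one of $W''$. So $\chi(W'')\le\chi(W)$, with equality only if $W''$ is isotopic to $W$.

Equality therefore holds throughout. We conclude that $W'\cong W$ and $\Phi\mathcal N(W)=\mathcal N(W')$.

**Step 3: conclusion.** By Irmak's theorem, $\Phi|_{\mathcal N(W)}$ is induced by a homeomorphism $\psi_W:W\to W'$, unique up to isotopy. If $W\subset W_1$ are full, then $\psi_{W_1}$ carries $\mathcal A$ to $\Phi\mathcal A$, hence $W$ to $W'$. By uniqueness it restricts to $\psi_W$.

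Any finite set of essential curves is nonperipheral in some full subsurface, and by symmetry every full subsurface of $\Sigma'$ is some $W'$. So the $\psi_W$ define an isomorphism of the full curve graphs extending $\Phi$. By [HMV, BDR], it is induced by a homeomorphism.

Any homeomorphism inducing $\Phi$ restricts to each $\psi_W$. Its action on all curves, and hence its isotopy class, is therefore determined. ∎

## 7. Proofs of the main results

A homeomorphism $\Sigma\to\Sigma'$ induces an isometry $X\to X'$ that respects the sets $P(\gamma)$.

**Theorem 7.1.** *For every $K$ there is $C$ such that every $(K,K)$-quasi-isometry $f:X\to X'$ is within distance $C$ of the isometry induced by a homeomorphism $\psi:\Sigma\to\Sigma'$. No other isotopy class induces an isometry at finite distance from $f$.*

*Proof.* Propositions 5.1 and 6.1 give $\psi$. After composing with $\psi^{-1}$, we may assume that $f$ maps $P(\gamma)$ into a uniform neighbourhood of itself for every nonseparating $\gamma$.

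Let $x=(c_1,\dots,c_{2g+1})$ and $y_0=f(x)$. Then $y_0$ is at bounded distance from every $P(c_j)$. Put $y_j=R_{c_j}(y_{j-1})$. By induction and Lemma 3.2(b),(c), we have $y_j\approx y_0$, and $y_j$ has bounded intersection with $c_1,\dots,c_j$. By Lemma 2.2,
$$f(x)\approx y_{2g+1}\approx x.$$

A self-homeomorphism that moves all markings a bounded distance fixes every nonseparating curve, by Lemma 3.3(d). By Proposition 6.1 it is isotopic to the identity. ∎

*Proof of Theorem A.* Use Proposition 2.3 to transfer the quasi-isometry to $X\to X'$, and apply Theorem 7.1. The point $\psi fx_0$ is at the constant distance $d(\psi x_0,x_0')$ from $\psi f\psi^{-1}x_0'$. So the isometry $\psi$ corresponds, up to finite distance, to conjugation by $\psi$. ∎

*Proof of Corollary B.* Part (1) is immediate from Theorem A.

For (2), we construct continuum many spaces satisfying $(*)$. For $n\ge1$, let $Z_n$ be obtained by identifying a point of a Cantor set with the last point of the ordinal space $\omega^n+1$. For an infinite set $I$ of positive integers, let $K_I$ be the one-point compactification of $\bigsqcup_{n\in I}Z_n$. Put
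$$E_I=2^{\mathbb N}\cup(2^{<\mathbb N}\times K_I).$$
Its topology is generated by the open subsets of the copies $\{s\}\times K_I$ and by the cones $U_s$. Here $U_s$ consists of all infinite words extending the finite word $s$, and all copies of $K_I$ indexed by words extending $s$, including $s$ itself. The space $E_I$ is compact, metrizable and totally disconnected, so it embeds in $S$.

Each cone is a copy of $E_I$. For clopen $A\subset K_I$, shifting copies of $A$ along the words $0^k$ gives $A\sqcup E_I\cong E_I$. Hence $E_I=K_I\sqcup U_0\sqcup U_1\cong E_I\sqcup E_I$. Every clopen set is a finite disjoint union of cones and clopen subsets of copies of $K_I$. So every clopen set meeting $2^{\mathbb N}$ is a copy of $E_I$, and $(*)$ holds.

A clopen subset of $E_I$ of finite Cantor–Bendixson rank lies in finitely many copies of the spaces $Z_m$, $m\in I$. Considering the identified points, we see that $E_I$ contains a clopen copy of $Z_n$ exactly when $n\in I$. The spaces $E_I$ are thus pairwise non-homeomorphic, and (1) applies.

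For (3), let $H$ be such a Polish group. Choose a quasi-isometry $q:H\to X$ and a quasi-inverse $\bar q$. Countably many translates of a bounded open set cover $H$, so after a bounded change we may assume that $q$ is Borel.

For $a\in H$, the maps $f_a(x)=q(a\,\bar q(x))$ are quasi-isometries of $X$ with uniform constants. By Theorem 7.1, each is within a uniform distance $C$ of a unique $\theta(a)\in\mathrm{Map}^\pm(\Sigma)$. By uniqueness, $\theta$ is a homomorphism. Since $\theta(a)x_0$ is uniformly close to $q(a)$, it is a quasi-isometry.

The graph of $\theta$ is
$$\{(a,\psi):d(f_ax,\psi x)\le C\text{ for all }x\in X\}.$$
This set is Borel because $X$ is countable. So $\theta$ is a Borel homomorphism between Polish groups, and it is continuous by Pettis's theorem. ∎
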